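# Mixed Hodge modules in single exponential time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the six operations on mixed Hodge modules, nearby cycles, and the perverse and weight truncations can be carried out by linear algebra. For any formula in these operations, the resulting $\mathcal D$-modules are computed with their Hodge and weight filtrations in single exponential time and polynomial space, however deeply the operations are nested. The method rests on a bound for generators and relations that is independent of the degrees of the defining equations. It applies to the mixed Hodge numbers of arbitrary quasi-projective varieties and to the Hodge filtration on the pieces of a $V$-filtration.

*Keywords:* mixed Hodge module, $V$-filtration, weight filtration, complexity

*MSC:* 14F10, 14Q20, 32S35, 68W30

## Introduction

The standard functors of algebraic $\mathcal D$-modules can be computed by Gröbner bases (see Oaku and Takayama, 2001). A mixed Hodge module in the sense of Saito (1990) also carries a Hodge filtration $F$ and a weight filtration $W$, which are much harder to follow through a computation. The central difficulty is the Hodge filtration on the pieces of a $V$-filtration. Rottner and Schulze (2018) compute it by raising a filtration index until a stopping criterion is met, and Rottner (2018) applies this to localizations and vanishing cycles. Blanco (2022) gives an algorithm for Hodge ideals. Lőrincz and Perlman (2026) compute both filtrations on localizations of the polynomial ring.

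We know of no complexity bounds for these methods. The alternative is resolution of singularities, for which the bounds of Bierstone et al. (2011) are not elementary in the dimension. A single exponential algorithm is available for the de Rham cohomology of smooth projective varieties (Scheiblechner, 2012). We are not aware of one for the weight filtration of singular varieties, or for compositions of Hodge theoretic functors.

In this article we make the whole formalism effective, with a single exponential bound. Consider a formula of length $r$ that builds a complex of mixed Hodge modules from the constant one. It may use the six operations, nearby cycles, and perverse and weight truncations. Suppose it involves affine spaces of dimension at most $n$ and polynomials of degree at most $d$, with rational coefficients of bit size at most $\ell$. Our main result (Theorem 3.7) is the following.

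> *The cohomology modules of this complex, with their filtrations $F$ and $W$, can be computed in time $d^{(nr)^{O(1)}}\ell^{O(1)}$ and in polynomial space.*

In particular, the mixed Hodge numbers of the cohomology, compactly supported cohomology and intersection cohomology of quasi-projective varieties can be computed in polynomial space (Corollary 4.1). This is the best possible complexity class, since connectedness is already PSPACE-hard (Scheiblechner, 2007). The problem of Rottner and Schulze is solved within the same bounds for all modules given by such formulas (Corollary 4.2).

We use neither Gröbner bases nor resolutions of singularities. After homogenization, all syzygies of a mixed Hodge module lie in a small box of degrees (Section 1). This follows from an acyclicity theorem of Chen and Dirks (2023), and resembles the regularity results for Hodge ideals of Mustață and Popa (2019). Hence a mixed Hodge module is encoded by finitely many matrices. Combining the box with a formula of Davis and Yang (2025), we turn the classical $b$-function test for membership in $V^\alpha$ into one linear system of bounded size (Section 2). Constructions of Beilinson (1987a,b) reduce all other functors to this one (Section 3).

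Nesting is harmless because each unary operation multiplies Bernstein's multiplicity by a controlled factor. The idea of such a linear estimate comes from the quantitative sheaf theory of Sawin et al. (2023). The complexity of sheaf operations was studied by Basu (2015).

We compute the bifiltered $\mathcal D$-modules, but not their rational structures, which involve periods. We make no attempt to optimize exponents.

## 1. Degree bounds for graded mixed Hodge modules

### 1.1. Width and multiplicity

We use Saito's algebraic mixed Hodge modules with rational coefficients. A mixed Hodge module $M$ on $\mathbb A^m$ is identified with the underlying left module over the Weyl algebra $D=\mathbb C\langle x,\partial\rangle$. The Hodge filtration is indexed as on the associated right module. Thus $\mathbb Q^H[m]$ is $\mathbb C[x]$ with its only jump at $-m$, and $F_p(M(k))=F_{p-k}M$. Put $S=\operatorname{gr}^FD=\mathbb C[x,\xi]$. We need the following facts (Saito, 1988, §§2.4, 5.1; 1990).

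- **(H1)** The functors $M\mapsto F_pW_wM$ are exact.
- **(H2)** If $M\ne0$, then $\operatorname{gr}^FM$ is a Cohen–Macaulay $S$-module of dimension $m$.
- **(H3)** The Koszul complex $\operatorname{gr}^F_p\operatorname{DR}M=[\operatorname{gr}^F_{p-m}M\to\dots\to\operatorname{gr}^F_pM]$ of $\xi$ is Grothendieck dual to $\operatorname{gr}^F_{-p}\operatorname{DR}\mathbb DM$.
- **(H4)** If $M$ is pure of weight $w$, then $\mathbb DM\cong M(w)$.

**Definition 1.1.** We say that $M$ has *width at most* $c\in\mathbb N$ if $F_{-c-1}M=0$ and $F_{-c-1}\mathbb DM=0$.

By (H1), this property passes to subquotients and extensions. Widths add under $\boxtimes$.

**Lemma 1.2.** *If $M$ has width at most $c$, then $\operatorname{gr}^F_p\operatorname{DR}M$ is exact for $|p|>c$, and $\operatorname{gr}^W_wM=0$ for $|w|>2c$.*

*Proof.* For $p<-c$ the complex is zero, and the case $p>c$ follows by (H3). Suppose $P=\operatorname{gr}^W_wM\ne0$, and let $p$ be minimal with $F_pP\neq0$. Then $\operatorname{gr}^F_p\operatorname{DR}P$ is not exact, so $|p|\le c$. The same argument for $\mathbb DP\cong P(w)$ gives $|p+w|\le c$. ∎

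**Definition 1.3.** Let the coordinates be divided into blocks with Euler vector fields $\theta_i$, and put $\theta=\sum\theta_i$. We call $M$ *graded* if it is the direct sum of the simultaneous generalized eigenspaces of the $\theta_i$, the eigenvalues are rational, and each $F_pM$ is homogeneous. We write $M^\chi$ for the generalized $\chi$-eigenspace of $\theta$ and call $\chi$ the *degree*.

Morphisms preserve the gradings, and subquotients of graded modules are graded. The spaces $F_pM^\chi$ are finite-dimensional. Put
$$H_M(z)=\sum_{p,\chi}\dim\operatorname{gr}^F_pM^\chi\,z^{2p+\chi},\qquad e(M)=\lim_{z\to1^-}(1-z)^mH_M(z).$$
All $x_i$ and $\xi_i$ raise $2p+\chi$ by one, so $e(M)$ is the multiplicity of Bernstein (1972). It is additive in exact sequences, is multiplicative under $\boxtimes$, and bounds the length of $M$. By (H2), the quotient of $\operatorname{gr}^FM$ by $m$ general linear forms has length $e(M)$. Hence $\operatorname{gr}^FM$ is generated by at most $e(M)$ elements.

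### 1.2. Degrees of generators and relations

Let $R$ be the Rees algebra of $(D,F)$. It is generated by $x_i$, $\partial_i$ and a central element $h$, of bidegrees $(p,\chi)=(0,1)$, $(1,-1)$ and $(1,0)$. The Rees module of a graded $M$ is $RM=\bigoplus_{p,\chi}F_pM^\chi$.

**Theorem 1.4.** *Let $M$ be a graded mixed Hodge module on $\mathbb A^m$ of width at most $c$. Then all generators in a minimal free resolution of $RM$ have their bidegrees in the box*
$$\Pi=\{(p,\chi)\mid -c\le p\le c,\ -m\le\chi\le0\}.$$

*Proof.* Since $h$ is injective on $RM$, we have $\operatorname{Tor}^R(\mathbb C,RM)=\operatorname{Tor}^S(\mathbb C,\operatorname{gr}^FM)$. This is the homology of the Koszul complex of $(x,\xi)$. In bidegree $(p,\chi)$, the Koszul complexes of $x$ and of $\xi$ are
$$K^x_{p,\chi}=[\operatorname{gr}^F_pM^{\chi-m}\to\dots\to\operatorname{gr}^F_pM^\chi],\qquad K^\xi_{p,\chi}=[\operatorname{gr}^F_{p-m}M^{\chi+m}\to\dots\to\operatorname{gr}^F_pM^\chi].$$
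The graded pieces of the $V$-filtration along the origin are the $M^\chi$. For this filtration, the filtered acyclicity theorem of Chen and Dirks (2023) states that $K^x_{p,\chi}$ is exact for $\chi>0$ and that $K^\xi_{p,\chi}$ is exact for $\chi<-m$. By Lemma 1.2, $K^\xi_{p,\chi}$ is also exact for $|p|>c$.

The total Koszul complex in bidegree $(p,\chi)$ is an iterated extension of shifts of the $K^x_{p-i,\chi+i}$ with $0\le i\le m$. It is also an iterated extension of shifts of the $K^\xi_{p,\chi-i}$ with $0\le i\le m$. So it is exact outside $\Pi$. ∎

### 1.3. Tables and codes

**Definition 1.5.** Let $M$ be graded. A *table of level $K$* of $M$ consists of the following data, for $|p|,|\chi|\le K$:

1. bases of the spaces $F_pM^\chi$, homogeneous for all $\theta_i$;
2. the matrices of $x_i$, $\partial_i$ and $h$ between these spaces;
3. the subspaces $F_pW_wM^\chi$.

A *code* of $M$ consists of bounds $c$ for the width and $e\ge1$ for the multiplicity, and a table of level $2c+m$. Morphisms and submodules are given by their matrices and subspaces in these tables. All matrices in our algorithms have rational entries.

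For $K\ge c+m+2$, a table has total dimension at most $eK^{O(m+1)}$, because $RM$ has at most $e$ generators and they lie in $\Pi$.

**Definition 1.6.** A *round of size $\Lambda$* consists of at most $\Lambda$ independent operations on matrices with at most $\Lambda$ rows and columns. The operations allowed are:

- a sum or product of at most $\Lambda$ matrices;
- forming a block matrix or a Kronecker product;
- computing a kernel, an image, or a solution of a linear system.

An algorithm on codes is *efficient* if it takes $(m+c+2)^{O(1)}$ rounds of a size $\Lambda$ with
$$\log\Lambda\le(m+c+2)^{O(1)}\log(2deK).$$
Here $d$ is the degree of a polynomial and $K$ is a level in the input, each taken to be $1$ if absent. An algorithm for a functor must also compute its action on morphisms.

**Lemma 1.7.** *On entries of bit size at most $\ell\geq2$, a sequence of $k$ rounds of size $\Lambda\ge2$ takes time $(\Lambda^k\ell)^{O(1)}$. It can also be performed in work space $(k\log\Lambda\log\ell)^{O(1)}$.*

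*Proof.* By Cramer's rule and Hadamard's inequality, a round multiplies the bit size by at most $\Lambda^{O(1)}$. Each operation takes polynomial time. It also has uniform circuits of polylogarithmic depth (Borodin et al., 1982), and hence needs only polylogarithmic space (Borodin, 1977). Space bounds add under composition. ∎

**Lemma 1.8.** *There is an efficient algorithm that computes from a code of $M$ a presentation of $RM$ and a table of any level $K$. It also extends morphisms and mixed Hodge submodules to level $K$. The filtration $W$ is not needed to extend the other data.*

*Proof.* Let $P$ be the free $R$-module on the basis elements with bidegree in $\Pi$. By Theorem 1.4, the map $P\to RM$ is surjective and its kernel is generated in $\Pi$. In bidegrees in $\Pi$, this map is evaluated by applying monomials $h^kx^a\partial^b$ with $|b|\le2c$. The evaluation stays within level $2c+m$, so linear algebra yields generators of the kernel. Each homogeneous piece of $RM$ is then the cokernel of an explicit matrix.

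Morphisms are determined on the generators. Mixed Hodge submodules, such as the $W_wM$, have width at most $c$, so they too are generated in $\Pi$. All matrices have size $e(K+c+m+2)^{O(m+1)}$. ∎

**Lemma 1.9.** *There are efficient algorithms for direct sums, kernels, images, cokernels, the functors $W_w$, Tate twists by $\pm1$, and $\boxtimes$. There is also one for regarding a module supported on a coordinate hyperplane as a module on that hyperplane.*

*Proof.* By (H1), subquotients are computed on each $F_pW_wM^\chi$ separately. The filtrations on $M\boxtimes M'$ are the tensor product filtrations. Only finitely many summands contribute to a given bidegree, since $F_pM^\chi=0$ for $\chi<-m-p-c$. A module supported on $\{x_m=0\}$ corresponds to $\ker x_m$ with the induced filtrations, which has the same width and multiplicity. ∎

## 2. Hodge and weight filtrations along a hypersurface

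In this section $M$ is a graded mixed Hodge module on $\mathbb A^m$, of width at most $c$ and multiplicity at most $e\geq1$. We fix a nonzero $f\in\mathbb Q[x]$ that is homogeneous in each block, of total degree $d\ge1$. Let $j$ be the inclusion of $\{f\ne0\}$.

### 2.1. Localizations and nearby cycles

The direct image of $M$ under the graph embedding of $f$ is $B=M[\partial_t]$, with $F_pB=\bigoplus_iF_{p-i}M\,\partial_t^i$. Put $s=-\partial_tt$ and $B^\chi=\bigoplus_iM^{\chi+di}\partial_t^i$. Then $B^\chi$ is the generalized $\chi$-eigenspace of $\theta-ds$, and similarly for each block.

Let $V^\bullet$ be the $V$-filtration of $B$ along $t=0$. It is a decreasing, discrete, rational filtration by $D[s]$-modules, which are therefore homogeneous. We have $tV^\alpha\subseteq V^{\alpha+1}$ and $\partial_tV^\alpha\subseteq V^{\alpha-1}$, and $s+\alpha$ is nilpotent on $\operatorname{gr}_V^\alpha$. We use the following facts.

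- **(V1)** The map $t\colon F_pV^\alpha\to F_pV^{\alpha+1}$ is bijective for $\alpha>0$. The map $\partial_t\colon F_p\operatorname{gr}_V^{\alpha+1}\to F_{p+1}\operatorname{gr}_V^\alpha$ is bijective for $\alpha<0$. For $\alpha>0$, the module $F_pV^\alpha$ depends only on the filtered module $j^*M$ (Saito, 1988, §3.2).

- **(V2)** The nearby cycles are $\psi_fM=\bigoplus_{0<\alpha\le1}\operatorname{gr}_V^\alpha$, with $F_p$ induced by $F_{p-1}B$. The summand for $\alpha=1$ is the unipotent part $\psi_{f,1}M$. The functor $\psi_f$ is exact and commutes with $\mathbb D$ up to one Tate twist. Up to sign, the morphism $N\colon\psi_fM\to\psi_fM(-1)$ acts by $s+\alpha$. If $M$ is pure of weight $w$, then $W$ is the monodromy filtration of $N$ centered at $w-1$ (Saito, 1990, §2).

- **(V3)** The map $s+1\colon F_{p-1}V^1\to F_pV^1$ is injective and strict. With the quotient filtrations,
$$j_*j^*M=V^1/(s+1)V^1,\qquad j_!j^*M=V^{>1}/(s+1)V^{>1}$$
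(Davis and Yang, 2025, Theorem 1.1, Corollary 1.2).

- **(V4)** The filtered module $\Xi_fM=V^1/(s+1)V^{>1}$ underlies the maximal extension of Beilinson (1987b). This is an exact functor of mixed Hodge modules, with exact sequences
$$0\to j_!j^*M\to\Xi_fM\to\psi_{f,1}M(-1)\to0,\qquad0\to\psi_{f,1}M\to\Xi_fM\to j_*j^*M\to0.$$
The surjection in the first sequence and the injection in the second compose to $N=s+1$ (see Saito, 1990, 2.23; Davis and Vilonen, 2022, §6; Davis and Yang, 2025, Theorem 1.1).

Let $\epsilon\colon B\to B/\partial_tB=M$ be the projection. By (V1), we have $\epsilon(F_pV^0)=F_pM$ and $V^0\cap\partial_tB=\partial_tV^1$. The adjunction morphisms $j_!j^*M\to M\to j_*j^*M$ are given by
$$[tg]\mapsto\epsilon(g)\quad(g\in V^{>0}),\qquad\epsilon(g)\mapsto[tg]\quad(g\in V^0).\tag{1}$$
Indeed, these maps are well defined, $D$-linear, and restrict to the identity on $\{f\ne0\}$.

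Put $e'=(d+1)^{m+1}e$. Let $A$ be the set of rational numbers with denominator at most $2e'^2$.

**Lemma 2.1.**

1. *The modules $j_*j^*M$, $j_!j^*M$, $\psi_fM$ and $\Xi_fM$ are graded, of multiplicity at most $e'$. The first two have width at most $c$, and the last two have width at most $c+1$.*
2. *For $\alpha\ge0$, the module $\operatorname{gr}_V^\alpha$ is killed by $(s+\alpha)^{e'+1}$. It is zero unless $\alpha\in A$.*
3. *We have $F_cB\subseteq V^{-2c}$.*

*Proof.* (1) The image of $B^\chi\cap V^\alpha$ in $\operatorname{gr}_V^\alpha$ has degree $\chi-d\alpha$. For $\alpha=1$, the same holds in $\Xi_fM$. The argument applies to each block, so the four modules are graded. The widths follow from $F_{-c-1}B=0$, from $\mathbb Dj_*=j_!\mathbb D$, and from (V2)–(V4).

For the multiplicities, let $\Gamma_\bullet$ be a good Bernstein filtration of $M$. Then $f^{-k}\Gamma_{(d+1)k}$ is an exhaustive compatible filtration of $M[1/f]$. Hence $e(j_*j^*M)\le(d+1)^me$, as in Bernstein (1972). By (V3) and (V1), the Hilbert series satisfy
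$$(1-z^2)H_{V^1}=z^dH_{j_*j^*M},\qquad H_{V^1/V^2}=(1-z^d)H_{V^1}.$$
The $V$-graded pieces of $V^1/V^2$ are the summands of $\psi_fM$, up to shifts of bidegree. Therefore
$$e(\psi_fM)=\tfrac d2\,e(j_*j^*M).$$
The sequences in (V4) give the remaining two bounds.

(2) The length of $\psi_fM$ is at most $e'$. This bounds the nilpotency order for $\alpha>0$. On $\operatorname{gr}_V^0$ we use $s^{k+1}=\pm\partial_t(t\partial_t)^kt$.

Suppose $\operatorname{gr}_V^\alpha\ne0$, where $\alpha>0$ has denominator $q$. The monodromy is defined over $\mathbb Q$, so all primitive $q$-th roots of unity are eigenvalues on $\psi_fM$. There are at least $\sqrt{q/2}$ of them, and at most $e'$. Thus $q\le 2e'^2$.

(3) Suppose $F_c\operatorname{gr}_V^\alpha\ne0$ with $\alpha<0$, and put $i=\lceil-\alpha\rceil$. By (V1), $F_{c-i}\operatorname{gr}_V^{\alpha+i}\ne0$. Hence $i\le2c$. ∎

### 2.2. Module membership problem for the $V$-filtration

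We filter $D[s]$ by the total order in $\partial$ and $s$. Consider the finite-dimensional space
$$G=\bigoplus_{d-m\le\chi\le d}F_cB^\chi.$$

**Proposition 2.2.** *Let $0\le\alpha\le2$ and*
$$b(s)=\prod_{\beta\in A,\ \alpha\le\beta<2c+3}(s+\beta)^{e'+1}.$$
*An element $g\in F_pB$ lies in $V^\alpha$ if and only if*
$$b(s)g\in t^{2c+2}\cdot F_{p+c+\deg b}D[s]\cdot G.\tag{2}$$

*Proof.* By Theorem 1.4 and Lemma 2.1, the Rees module of $j_*j^*M$ is generated in $\Pi$. By (V3), its generators lift to elements of $V^1\cap G$, with filtration indices between $-c$ and $c$. The kernel of $F_kV^1\to F_kj_*j^*M$ is $(s+1)F_{k-1}V^1$. Induction on $k$ now shows that these lifts generate $F_\bullet V^1$ over $F_\bullet D[s]$. In particular,
$$F_kV^1\subseteq F_{k+c}D[s]\cdot G.$$

If $g\in V^\alpha$, then Lemma 2.1(2) and (V1) give
$$b(s)g\in F_{p+\deg b}V^{2c+3}=t^{2c+2}F_{p+\deg b}V^1.$$
This proves (2).

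Conversely, by Lemma 2.1(3), the right hand side of (2) lies in $V^2\subseteq V^\alpha$. The operator $b(s)$ is bijective on $\operatorname{gr}_V^\beta$ for each $\beta<\alpha$. So $b(s)g\in V^\alpha$ implies $g\in V^\alpha$. ∎

For $g\in B^\chi$, only monomials $x^a\partial^bs^i$ with $|a|\le|b|+|\chi|+m$ contribute to (2). Thus (2) is a finite linear system for the subspace $F_pV^\alpha\cap B^\chi$.

### 2.3. Weight filtrations

Let $P$ be $\psi_fM$ or $\Xi_fM$. Define $L_kP$ as $\psi_f(W_{k+1}M)$ or $\Xi_f(W_kM)$, respectively, and put $W_{i,k}=W_iP\cap L_kP$.

**Lemma 2.3.** *The weight filtration of $P$ is the monodromy filtration of $N$ relative to $L$. Consequently, omitting Tate twists,*
$$\begin{aligned}W_{k+i,k}&=L_kP\cap(N^{i+1})^{-1}(W_{k-i-2,k})&&(i\ge0),\\W_{k-i,k}&=W_{k-i,k-1}+N^iW_{k+i,k}&&(i\ge1).\end{aligned}\tag{3}$$

*Proof.* The morphism $N$ lowers weights by two. By exactness and strictness, it remains to treat the case where $M$ is pure, say of weight $w$. For $\psi_f$ this is (V2).

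For $\Xi_f$ we argue as in Beilinson and Bernstein (1993). The module $j_!j^*M$ has weights at most $w$, and $j_*j^*M$ has weights at least $w$. So for $i\ge1$, the sequences in (V4) identify $N^i\colon\operatorname{gr}^W_{w+i}\Xi_fM\to\operatorname{gr}^W_{w-i}\Xi_fM$ with
$$N^{i-1}\colon\operatorname{gr}^W_{w+i-2}\psi_{f,1}M\to\operatorname{gr}^W_{w-i}\psi_{f,1}M.$$
This is an isomorphism by (V2). The formulas (3) hold for every relative monodromy filtration (Deligne, 1980, 1.6.13; Saito, 1990, §1.1). ∎

---

**Algorithm 2.4.** *From a graded module and a homogeneous polynomial, this algorithm computes nearby cycles and both localizations.*

**Require:** A code of $M$, and $f$ as above.

**Ensure:** Codes of $\psi_fM$, $j_!j^*M$ and $j_*j^*M$, with the adjunction morphisms.

1. For $\alpha\in A\cap[0,2]$ and $|p|,|\chi|\le2c+m+d+4$, compute $F_pV^\alpha\cap B^\chi$ by Proposition 2.2.
2. Form tables of $\psi_fM$ and $\Xi_fM$, without $W$, by (V2) and (V4). Record the action of $N$.
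3. Compute $L$ by intersecting the spaces of Step 1 with the $(W_kM)[\partial_t]$.
4. Compute $W$ by (3), for increasing $k$ and decreasing $i$.
5. Return $\psi_fM$, the submodule $j_!j^*M$ and the quotient $j_*j^*M$ of $\Xi_fM$, and the maps (1).

---

**Proposition 2.5.** *Algorithm 2.4 is correct and efficient. The filtrations $F$ and $W$ on $j_*j^*M$ depend only on the bifiltered $\mathcal D$-module $j^*M$.*

*Proof.* We have $\deg b=O((c+1)e'^5)$. So Step 1 needs a table of $M$ of level $((c+1)e')^{O(1)}$, which Lemma 1.8 provides. The linear systems have size $((c+1)e')^{O(m+1)}$ and are independent of each other. Each $V^{>\alpha}$ that we need is $V^{\alpha'}$ for the next element $\alpha'$ of $A$. Step 3 is correct because the $V$-filtration of a submodule is the induced one.

By Lemma 1.2, Step 4 consists of $O((c+1)^2)$ sums, images and preimages. These involve mixed Hodge submodules of $P$ and the morphisms $N^i$. They are computed by Lemmas 1.8 and 1.9, which do not need $W$ for this purpose.

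A morphism $M\to M'$ acts coefficientwise on $M[\partial_t]$, and so on all outputs. The last claim follows from (V1), (V3), (V4) and Lemma 2.3. ∎

## 3. Functors of mixed Hodge modules on affine spaces

### 3.1. Homogenization

Let $\mathbb A^n$ have coordinates $z_i$, and let $\mathbb A^{2n}$ have blocks of coordinates $(u_i,x_i)$. Let $J\colon T_n\to\mathbb A^{2n}$ be the inclusion of $\{u_1\cdots u_n\ne0\}$. Define $q\colon T_n\to\mathbb A^n$ by $z_i=x_i/u_i$.

**Definition 3.1.** The *homogenization* of a mixed Hodge module $M$ on $\mathbb A^n$ is $\widehat M=J_*q^*M[n]$. By a *code* of $M$ we mean a code of $\widehat M$.

Homogenization is exact and faithful, and commutes with $\boxtimes$. As a module, $\widehat M=\bigoplus_{\lambda\in\mathbb Z^n}u^\lambda M$. The torus $\mathbb G_m^n$ preserves its Hodge filtration, by functoriality of $J_*$. Hence $\widehat M$ is graded.

To compute $\widehat M$, it suffices to find any graded mixed Hodge module whose restriction to $T_n$ is $q^*M[n]$ as a bifiltered $\mathcal D$-module. By Proposition 2.5, applying $J_*J^*$ then gives a code of $M$. We call this step *normalization*. For example, normalizing $\mathbb C[u,x]$ gives a code of $\mathbb Q^H[n]$, and normalizing $W_{w+n}\widehat M$ gives a code of $W_wM$.

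**Lemma 3.2.** *From a code of $M$, an efficient algorithm computes a presentation of the Rees module of $(M,F)$ by operators of order and degree $O(c+n)$. It also computes generators of each $(W_wM,F)$.*

*Proof.* The map $\rho\colon\widehat M\to M$, $u^\lambda g\mapsto g$, sends $F_{p-n}W_{w+n}\widehat M$ onto $F_pW_wM$. On $u^\lambda M$, it turns the operators $u_i$, $x_i$, $\partial_{x_i}$, $\partial_{u_i}$ into $1$, $z_i$, $\partial_{z_i}$, $\lambda_i-z_i\partial_{z_i}$. Apply this substitution to the generators and relations from Lemma 1.8.

To see that all relations are obtained, divide the free module by the relations $(\theta_i-\lambda_i)g$ for its generators $g\in u^\lambda M$. On $T_n$, the quotient is the pullback of a free module on $\mathbb A^n$. Taking torus invariants is exact, which proves the claim. The bounds on the operators follow from the shape of $\Pi$. ∎

### 3.2. Localizations, nearby cycles and direct images

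Let $p\colon\mathbb A^{n+1}\to\mathbb A^n$ be the projection along the last coordinate $t$. Write $(v,y)$ for the last block of $\mathbb A^{2n+2}$, so that $t=y/v$.

**Lemma 3.3.** *There are efficient algorithms for the following functors:*

1. *$j_*j^*$ and $j_!j^*$ along a hypersurface $\{f=0\}\subset\mathbb A^n$, with their adjunction morphisms;*
2. *$\psi_t$ and $\psi_{t,1}$, from modules on $\mathbb A^{n+1}$ to modules on $\mathbb A^n$;*
3. *$\mathcal H^0p_*$ and $\mathcal H^0p_!$.*

*Each adds $O(1)$ to $c$ and multiplies $e$ by at most $((n+2)d)^{O(n+1)}$, where $d=\deg f$ in (1) and $d=1$ otherwise.*

*Proof.* (1) Apply Algorithm 2.4 to $\widehat M$ and $\hat f=(u_1\cdots u_n)^df(x/u)$, and normalize. The result is correct by smooth base change.

For (2) and (3), let $M'$ be the shifted pullback of $M$ to $T_n\times\mathbb A^1_t$. Over $T_n$ and $v\neq0$, the module $\widehat M$ is $M'\boxtimes\mathbb Q^H_{\mathbb G_m}[1]$ in the coordinates $(t,v)$.

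(2) Compute $P=\psi_y\widehat M$ and regard it as a graded module on $\mathbb A^{2n}\times\mathbb A^1_v$. Let $P_\lambda$ be the generalized eigenspaces of $v\partial_v$. Since $v\partial_v$ is locally finite, the hyperplane $v=1$ is non-characteristic. So $P'=P/(v-1)P$ is a mixed Hodge module, and $F_kW_wP'$ is the image of $F_{k-1}W_{w+1}P$.

By (V1) for the divisor $v=0$, the map $v\colon P_\lambda\to P_{\lambda+1}$ is a bifiltered isomorphism for $\lambda>-1$. Hence
$$P'=\bigoplus_{-1<\lambda\le0}P_\lambda,$$
and a table of $P'$ can be read off from one of $P$. As a $\mathcal D$-module, $P'$ is $\psi_vP$, so Lemma 2.1 bounds its multiplicity. Non-characteristic restriction adds at most one to the width.

Where $v\ne0$, the functions $y$ and $t$ define the same hypersurface, and $y\partial_y=t\partial_t$. They therefore give the same $V$, $F$, $N$ and $L$, and so the same $W$. Thus $P'$ restricts on $T_n$ to the bifiltered module $\psi_tM'$, naturally in $M$. It remains to normalize. For $\psi_{t,1}$ we keep only the summand with $\alpha=1$.

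(3) Let $\pi$ be the projection along the last block, and let $i$ be its zero section. For graded modules, the natural morphisms $\pi_*\to i^*$ and $i^!\to\pi_!$ are isomorphisms (Kashiwara and Schapira, 1990, Proposition 3.7.5). Let $j_v$ be the inclusion of $\{v\ne0\}$. Over $T_n$, the Künneth formula gives
$$i^*\widehat M\cong p_*M'[1]\otimes H^\bullet(\mathbb G_m),\qquad i^!j_{v!}j_v^*\widehat M\cong p_!M'[1]\otimes H_c^\bullet(\mathbb G_m).$$
Since $p$ is affine, $\mathcal H^kp_*=0$ for $k>0$ and $\mathcal H^kp_!=0$ for $k<0$. Therefore, naturally in $M$,
$$\mathcal H^0p_*M'\cong\mathcal H^0i^*\widehat M(1),\qquad\mathcal H^0p_!M'\cong\mathcal H^0i^!j_{v!}j_v^*\widehat M.$$
We compute $\mathcal H^0i^*$ by taking the cokernel of $j_!j^*\to\operatorname{id}$, first for $v$ and then for $y$. We compute $\mathcal H^0i^!$ by taking the kernels of $\operatorname{id}\to j_*j^*$ in the same way. Finally we normalize.

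In each case the bounds on $c$ and $e$ follow from Lemma 2.1. ∎

A bounded complex is coded by codes of its terms and the matrices of its differentials. Its parameters $c$ and $e$ are those of the direct sum of its terms. Exact functors are applied term by term.

**Lemma 3.4.** *There are efficient algorithms for $p_*$ and $p_!$ on bounded complexes, with the same bounds on $c$ and $e$ as in Lemma 3.3.*

*Proof.* The functor $p_*$ is the left derived functor of $\mathcal H^0p_*$ (Beilinson, 1987a, §3; Saito, 1990, Theorem 4.3). A module $P$ is acyclic for it if and only if $\mathcal H^{-1}p_*P=0$. Moreover, $p^*(\mathcal H^{-1}p_*P)[1]$ is a submodule of $P$ (Beilinson et al., 1982, 4.2.6).

Let $j$ be the inclusion of $\{t\ne a\}$, for a number $a$. Modules supported on $\{t=a\}$ are acyclic. So is every $j_!j^*M$. Indeed, suppose it contains $Q=p^*L[1]$. By exactness, $j_!j^*Q\to j_!j^*M$ is injective, and it factors through $j_!j^*Q\to Q$. The kernel of the latter map is $L$, placed on $\{t=a\}$. Hence $L=0$.

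The terms of a complex $C$ have at most $e$ composition factors in total. So for some $a\in\{0,\dots,e\}$, none of them is supported on $\{t=a\}$, and then $j_!j^*C\to C$ is surjective. We try all these $a$ in parallel and take the first for which the map is surjective. Its kernel $C'$ is supported on $\{t=a\}$. Thus
$$p_*C\cong\operatorname{Cone}\big(\mathcal H^0p_*C'\to\mathcal H^0p_*j_!j^*C\big),$$
with $\mathcal H^0p_*$ applied term by term. For $p_!$ we use dually an injection $C\to j_*j^*C$ and its cokernel. ∎

### 3.3. Expressions in the six operations

**Definition 3.5.** An *expression* is a formula that builds an object of $D^b\mathrm{MHM}$ of an affine space from $\mathbb Q^H$ on a point, using these operations:

- $\varphi_*$, $\varphi_!$, $\varphi^*$, $\varphi^!$, for polynomial maps $\varphi$ of affine spaces;
- $\otimes$, $\mathcal Hom$, $\mathbb D$, $\oplus$, shifts $[\pm1]$ and twists $(\pm1)$;
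- $\psi_f$ and $\psi_{f,1}$, for polynomials $f$;
- the perverse truncations $\tau_{\le k}$ and $\tau_{\ge k}$, and the functors $\mathcal H^k$, $W_w\mathcal H^k$ and $\mathcal H^k/W_w$.

All polynomials have rational coefficients. The *length* is the number of operations, with repeated subexpressions counted repeatedly.

For $\varphi\colon\mathbb A^a\to\mathbb A^b$, let $i$ be the inclusion of its graph and let $p_1$, $p_2$ be the projections of $\mathbb A^a\times\mathbb A^b$. Then
$$\begin{aligned}\varphi_*&=p_{2*}\,i_*i^*\,p_1^*,&\varphi_!&=p_{2!}\,i_*i^*\,p_1^*,\\\varphi^*&=p_{1*}\,i_*i^*\,p_2^*,&\varphi^!&=p_{1*}\,i_*i^!\,p_2^*(a)[2a].\end{aligned}\tag{4}$$
Here $p_1^*$ and $p_2^*$ are external products with a constant module. The graph is an intersection of $b$ hypersurfaces. Hence $i_*i^*$ is a composition of $b$ functors $\operatorname{Cone}(j_!j^*\to\operatorname{id})$, and $i_*i^!$ is a composition of $b$ functors $\operatorname{Cone}(\operatorname{id}\to j_*j^*)[-1]$ (Saito, 1990, §4.4).

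---

**Algorithm 3.6.** *From an expression, this algorithm computes the cohomology modules with both filtrations.*

**Require:** An expression $\mathcal E$.

**Ensure:** Presentations of all $(\mathcal H^k\mathcal E,F)$, and generators of all $(W_w\mathcal H^k\mathcal E,F)$.

1. Replace $C\otimes C'$ by $\Delta^*(C\boxtimes C')$, and $\mathcal Hom(C,C')$ by $\Delta^!(\mathbb DC\boxtimes C')$, where $\Delta$ is the diagonal.
2. Move each $\mathbb D$ to the leaves by dualizing the operations it passes. Delete it there.
3. Replace $\psi_f$ by $\psi_t\circ(\operatorname{id},f)_*$, and likewise $\psi_{f,1}$. Expand all direct and inverse images by (4).
4. Evaluate from the leaves to the root on coded complexes, using Lemmas 1.9, 3.3 and 3.4 and normalization.
5. Return the cohomology modules, converted by Lemma 3.2.

---

**Theorem 3.7.** *Let $n,r,d,\ell\ge2$. Let $\mathcal E$ be an expression of length at most $r$, in affine spaces of dimension at most $n$. Suppose its polynomials have degree at most $d$ and coefficients of bit size at most $\ell$. Then Algorithm 3.6 is correct and runs in time*
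$$d^{(nr)^{O(1)}}\ell^{O(1)}.$$
*It can be implemented in work space $(nr\log d\log\ell)^{O(1)}$. The operators in the output have order and degree $O(nr)$.*

*Proof.* Duality exchanges $*$ with $!$, the two truncations, and weight submodules with weight quotients. It commutes with $\boxtimes$ and $\oplus$, and with nearby cycles up to a twist. So Steps 1 to 3 preserve the value of $\mathcal E$, and they duplicate no subexpression. Correctness then follows from the lemmas cited in Steps 4 and 5.

Each original operation is replaced by $O(n)$ efficient algorithms, on spaces of dimension $O(n)$. Together these add $O(n)$ to the width. They multiply the total multiplicity by at most $(nd)^{O(n^2)}$. At a binary operation, the widths of the two arguments are at most added, and their multiplicities are added or multiplied. By induction on the formula, every intermediate complex satisfies
$$c=O(nr),\qquad\log e=O\big(n^2r\log(nd)\big).$$
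The whole computation therefore consists of $(nr)^{O(1)}$ rounds of a size $\Lambda$ with $\log\Lambda=(nr)^{O(1)}\log d$. Lemmas 1.7 and 3.2 give the stated bounds. ∎

## 4. Applications to Hodge numbers and $V$-filtrations

### 4.1. Mixed Hodge numbers of quasi-projective varieties

**Corollary 4.1.** *Let $X=V(f_1,\dots,f_\sigma)\setminus V(g_1,\dots,g_\sigma)\subseteq\mathbb P^n$ be given by forms of degree at most $d$, with rational coefficients of bit size at most $\ell$. The mixed Hodge numbers of all $H^k(X)$ and $H^k_c(X)$ can be computed in time $(\sigma d)^{n^{O(1)}}\ell^{O(1)}$, and in polynomial space. The same holds for $IH^k(X)$ if $X$ is equidimensional.*

*Proof.* Assume first that $\sigma\le n+1$. We use Jouanolou's trick. Let $\widetilde X$ be the set of pairs $(E,y)$, where $E$ is an $(n+1)\times(n+1)$ matrix with columns $E_k$, such that
$$E^2=E,\qquad\operatorname{tr}E=1,\qquad f_i(E_k)=0,\qquad\sum_{i,k}y_{ik}\,g_i(E_k)=1.$$
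The map $\widetilde X\to X$ that takes the image of $E$ is a composition of two affine space bundles, of known total rank $\mu$. Hence $X$ and $\widetilde X$ have the same cohomology and intersection cohomology, and $H_c^k(X)\cong H_c^{k+2\mu}(\widetilde X)(\mu)$.

Write $\widetilde X=\varphi^{-1}(0)$, and let $o$ be the inclusion of the origin in the target of $\varphi$. The constant complex of $\widetilde X$ is the expression $\varphi^*o_*\mathbb Q^H$. If $\widetilde X$ is equidimensional of dimension $\delta$, its intersection complex is $\operatorname{gr}^W_\delta\mathcal H^\delta$ of this expression (Saito, 1990, §4.5). Here $\delta$ is the largest $k$ with $\mathcal H^k\ne0$. Now take direct images to a point and apply Theorem 3.7. The resulting mixed Hodge structures on $H^k$ and $H^k_c$ are those of Deligne (Saito, 2000).

For general $\sigma$, multiply the forms by powers of the variables so that all have degree $d$. This leaves at most $\sigma'=(n+1)\sigma$ forms in each list. The zero set of the $f_i$ is then cut out by $n+1$ forms $\sum_ia^{i-1}f_i$ with integers $0\le a\le\sigma'd^n$. Indeed, at each stage at most $d^n$ components must be cut, by Bézout's theorem, and each excludes fewer than $\sigma'$ values of $a$.

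We try all choices. A choice is valid if, for each $i$, the set where the chosen forms vanish and $f_i$ does not is empty. This is decided by the first case. The $g_i$ are treated in the same way. ∎

### 4.2. Hodge filtration on the pieces of a $V$-filtration

**Corollary 4.2.** *Let $M=\mathcal H^k\mathcal E$ for an expression $\mathcal E$ as in Theorem 3.7. Let $f$ be a nonconstant polynomial satisfying the same bounds, and let $0<\alpha\le1$. Then a finite set of generators of $F_\bullet V^\alpha(M[\partial_t])$ over $F_\bullet D[s]$ can be computed within the bounds of Theorem 3.7.*

*Proof.* Consider $\widehat M$ and $\hat f$, and use the notation of Section 2 for them. The proof of Proposition 2.2 shows that $F_\bullet V^1$ is generated inside $G$. Now apply Theorem 1.4 to $\psi_{\hat f}\widehat M$. It shows that the $\operatorname{gr}_V^\beta$ with $\alpha\le\beta<1$ are generated by elements of $F_pB^\chi$ with $|p|\le c+2$ and $-m\le\chi\le\deg\hat f$. So the spaces found in Step 1 of Algorithm 2.4 generate $F_\bullet V^\alpha$.

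Over $T_n$, multiplying $t$ by a monomial in $u$ identifies the graphs of $\hat f$ and $f\circ q$. This substitution preserves $F$, $V$ and $s$, and is the identity on $u=1$. On a homogeneous element, $u_i\partial_{u_i}$ acts by an operator of order one in $\partial_{x_i}$ and $s$. Hence the map $\rho$ of Lemma 3.2, applied coefficientwise, gives the required generators. ∎

**Remark 4.3.** For $M=\mathbb Q^H[n]$ and reduced $f$, these generators give the Hodge ideals by the formula of Mustață and Popa (2020, Theorem A′). Theorem 3.7 itself covers the Hodge and weight filtrations on local cohomology modules, on the cohomology of Milnor fibers at rational points, and on limit cohomology in polynomial families, since all of these are given by expressions.
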